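\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Gaussian domination, effective resistances, and non-compact sigma models of complex type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider lattice sigma models whose spins are positive definite Hermitian matrices or, more generally, points of a symmetric space $G/K$ with $G$ a complex reductive group. On every finite graph and at every temperature, we bound their two-point functions by those of the Brownian motion of $G/K$, run for a time equal to the effective resistance. The bound is sharp. It implies that these models have no disordered phase in dimension $d\ge3$, and that in dimension two their correlations obey power-law bounds at every coupling. For targets of complex type and arbitrary rank, this answers a question of Spencer and Zirnbauer. The proof derives the log-concavity of the horospherical marginal from Berndtsson's theorem on Bergman kernels.
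\end{abstract}

\tableofcontents

\section{Introduction}

We begin with what is known about sigma models with a non-compact target and with the obstruction that appears in higher rank. The results are then described in the order in which they are proved.

\subsection*{Context}

A lattice sigma model is a random map from a graph to a symmetric space $G/K$, with a $G$-invariant weight that keeps neighbouring spins close to each other. Non-compact targets were introduced by Wegner \cite{Weg} in the theory of disordered conductors. The space $\mathbf{GL}(n,\C)/\mathbf U(n)$ is the non-compact form of the target attached to systems with a sublattice symmetry \cite{GW}. It is also the non-compact dual of the target of the principal chiral model.

For such targets the spins may escape to infinity as the volume grows, and the basic problem is to bound their moments uniformly in the volume. The closest earlier results are the following.

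\begin{itemize}
\item For the hyperbolic plane, Spencer and Zirnbauer \cite{SZ} obtained uniform moment bounds on periodic boxes $\Lambda\subset\Z^d$, $d\ge3$, at inverse temperature $\beta\ge3/2$ and with an external field $h\ge1/|\Lambda|$. They pass to horospherical coordinates, integrate out the coordinate along the horocycles, and apply the Brascamp--Lieb inequality \cite{BL} and a Ward identity to the resulting convex action.
\item The method extends to real hyperbolic spaces and to all $\beta>0$. The horospherical integral is Gaussian, and the logarithm of the determinant it produces is convex by the matrix-tree theorem. This observation is usually credited to Brydges; see \cite{DSZ} and the survey \cite{BH}.
\item A Mermin--Wagner theorem for real hyperbolic spaces was proved in \cite{BHS}.
\item Duncan, Niedermaier and Seiler \cite{DNS,NS} showed that non-amenability of $G$ forces a form of symmetry breaking in every dimension. This mechanism gives no bound on the spins.
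\end{itemize}

The primary open question listed in \cite[Section 1]{SZ} is whether analogous moment bounds hold in higher rank. There the horospherical group is not abelian. The action is then a polynomial of degree larger than two in the horospherical variables, and their integral is no longer a determinant. We know of no published bound of this kind for an irreducible target of rank at least two.

In this paper we answer the question for every symmetric space of complex type, that is, for $G/K$ with $G$ a complex reductive group. This class contains $\mathbf{GL}(n,\C)/\mathbf U(n)$ and one irreducible space for each complex simple Lie algebra, the exceptional ones included. We need neither low temperature nor reflection positivity, and the graph and the couplings are arbitrary. The complex structure is essential to the proof: higher rank spaces which are not of complex type, such as $\mathbf U(n,n)/\mathbf U(n)\times\mathbf U(n)$, are not covered.

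\subsection*{Main results}

In Section \ref{sec-model} we define two models, one with the standard nearest-neighbour action and one with heat kernel weights. The spins are written in horospherical coordinates as $P_i=u_ie^{t_i}u_i^*$, where $u_i$ is unipotent and $t_i$ is diagonal.

Section \ref{sec-concave} contains the main step. Theorem \ref{thm-concave} states that, in both models, the density of $(t_i)$ is that of the Gaussian free field multiplied by a log-concave function. We do not compute the integral over $(u_i)$. We identify its inverse with a Bergman kernel and apply a theorem of Berndtsson \cite{Ber06}.

In Section \ref{sec-compare} we combine this with the Weyl group symmetry of the spherical functions. The outcome is Theorem \ref{thm-compare}, a comparison of the relative position of two spins with a Brownian motion at time $R(i,j)$, the effective resistance. For the irreducible character $\chi_\mu$ of highest weight $\mu$ it reads
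\[
\E\left(\frac{\chi_\mu(P_i^{-1}P_j)}{\chi_\mu(I)}\right)\le\exp\left(\frac12\langle\mu,\mu+2\rho\rangle R(i,j)\right).
\]
Equality holds for heat kernel weights on any tree.

Section \ref{sec-appl} draws the consequences. At every temperature, the symmetry is broken from $G$ to $K$ on every transient graph, and in dimension $d\ge3$ the covariance of $(t_i)$ is comparable, as a quadratic form, to the lattice Green function. In dimension two, the zonal spherical correlation decays at most like a power of the distance.

For positive definite matrices, the moment bound takes the following form.

\begin{theorem}\label{thm-intro}
Let $(V,E)$ be a finite connected graph with couplings $\beta_e>0$, and let $o\in V$. Let $(P_i)_{i\in V}$ be random positive definite Hermitian $n\times n$ matrices with $P_o=I$ and with law proportional to
\[
\exp\bigg(-\frac12\sum_{e=\{i,j\}\in E}\beta_e\tr\big(P_i^{-1}P_j+P_j^{-1}P_i\big)\bigg)\prod_{i\ne o}dP_i,
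\]
where $dP$ is the $\mathbf{GL}(n,\C)$-invariant measure. Then for all $i,j\in V$ and all integers $k\ge1$,
\[
\E\left[\left(\frac1n\tr(P_i^{-1}P_j)\right)^k\right]\le\exp\left(\frac{k(k+n-1)}2\,R(i,j)\right).
\]
In particular, on boxes of $\Z^d$, $d\ge3$, with wired boundary condition and any constant coupling $\beta>0$, every moment is bounded uniformly in $i$, $j$ and the box.
\end{theorem}

\subsection*{Notations}

\begin{itemize}
\item $M^*$ is the conjugate transpose of a matrix $M$, and $\|M\|^2=\tr(M^*M)$. The imaginary unit is written $\ii$.
\item For Hermitian matrices we set $\langle Y,Y'\rangle=\tr(YY')$ and $|Y|^2=\langle Y,Y\rangle$. The entries of a diagonal matrix $t$ are $t^1,\dots,t^n$.
\item A \emph{network} is a connected, locally finite graph $(V,E)$, possibly with multiple edges, equipped with conductances $\beta_e>0$. Its effective resistance is $R(i,j)$. We refer to \cite{LP} for electrical networks.
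\item If the network is finite and has a root $o$, we put $V'=V\setminus\{o\}$. Functions on $V'$ are extended by $0$ at $o$.
\item For a real or Hermitian valued function $f$ on $V'$, the Dirichlet form and its dual form are
\[
\mathcal E(f)=\sum_{e=\{i,j\}}\beta_e|f_i-f_j|^2,\qquad \Gamma(f)=\sum_{i,j\in V'}\Gamma_{ij}\langle f_i,f_j\rangle.
\]
Here $(\Gamma_{ij})$ is the inverse of the matrix of $\mathcal E$ on $\R^{V'}$, so that $\Gamma_{jj}=R(o,j)$.
\end{itemize}

\section{Sigma models on symmetric spaces of complex type}\label{sec-model}

\subsection{The target and its horospherical coordinates}

The facts recalled in this subsection and the next one are classical; see \cite{Hel}. Let $G\subset\mathbf{GL}(n,\C)$ be a connected complex algebraic subgroup which is stable under $g\mapsto g^*$. Every connected complex reductive group has such a realization. Put $K=G\cap\mathbf U(n)$, and let $\mathfrak p$ be the space of Hermitian matrices in the Lie algebra $\mathfrak g$ of $G$. We identify $G/K$ with
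\[
X=\{gg^*:g\in G\}=\exp\mathfrak p,
\]
on which $G$ acts by $P\mapsto gPg^*$. We equip $X$ with the invariant metric $\tr\big((P^{-1}dP)^2\big)$. Its distance, volume measure and Laplace--Beltrami operator are denoted by $\dist$, $dP$ and $\Delta$. The curves $r\mapsto ge^{rY}g^*$, $Y\in\mathfrak p$, are geodesics of speed $|Y|$, and $P\mapsto P^{-1}$ is an isometry.

Let $\fa\subset\mathfrak p$ be a maximal abelian subspace, identified with its dual. For each root $\alpha\in\fa$ choose $E_\alpha\ne0$ in $\mathfrak g$ such that $[t,E_\alpha]=\langle\alpha,t\rangle E_\alpha$ for $t\in\fa$. Let $W$ be the Weyl group, fix a system of positive roots, and set
\[
\rho=\frac12\sum_{\alpha>0}\alpha,\qquad N=\exp\Big(\bigoplus_{\alpha>0}\C E_{-\alpha}\Big).
\]
After a unitary change of basis, $\fa$ consists of real diagonal matrices and $N$ of lower triangular matrices with unit diagonal. By the Iwasawa decomposition, each $P\in X$ can be written in a unique way as
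\begin{equation}\label{eq-horo}
P=ue^tu^*,\qquad u\in N,\quad t=t(P)\in\fa.
\end{equation}
For $G=\mathbf{GL}(n,\C)$ this is the Cholesky decomposition. In these coordinates,
\begin{equation}\label{eq-vol}
dP=e^{2\langle\rho,t\rangle}\,du\,dt,
\end{equation}
where $du$ is a Haar measure on $N$. If $u=\exp(\sum_{\alpha>0}z_\alpha E_{-\alpha})$, then $du$ is a multiple of the Lebesgue measure in the complex variables $z_\alpha$. The entries of $u$ and $u^{-1}$ are holomorphic polynomials in these variables.

\subsection{Spherical functions and Brownian motion}

For $\lambda\in\fa$, the spherical function of index $\lambda$ is
\begin{equation}\label{eq-sph}
\varphi_\lambda(P)=\int_Ke^{\langle\lambda-\rho,\,t(kPk^*)\rangle}\,dk,
\end{equation}
where $dk$ is the normalized Haar measure. It is positive and $K$-invariant, and satisfies (\cite[Chapter IV, \S4]{Hel})
\begin{equation}\label{eq-weyl}
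\varphi_\rho=1,\qquad\varphi_{w\lambda}=\varphi_\lambda\quad(w\in W),\qquad\varphi_\lambda(P^{-1})=\varphi_{-\lambda}(P).
\end{equation}
We extend it to a $G$-invariant function of two points by
\[
\varphi_\lambda(gg^*,Q)=\varphi_\lambda\big(g^{-1}Q(g^{-1})^*\big).
\]

Let $\pi$ be the irreducible holomorphic representation of $G$ with highest weight $\mu$, endowed with a $K$-invariant inner product. Let $\chi_\mu$ be its character and $v$ a unit highest weight vector. Since $\pi(u^*)v=v$ for $u\in N$, we have $(\pi(P)v,v)=e^{\langle\mu,t(P)\rangle}$. Averaging over $K$ and using Schur's lemma gives
\begin{equation}\label{eq-char}
\varphi_{\rho+\mu}(P,Q)=\frac{\chi_\mu(P^{-1}Q)}{\chi_\mu(I)}.
\end{equation}

Let $(B_s)_{s\ge0}$ be the diffusion on $X$ with generator $\frac12\Delta$ started at $I$, and let $p_s(P,Q)$ be its transition density. The process $t(B_s)$ is a Brownian motion in $\fa$ with drift $\rho$, and the law of $B_s$ is $K$-invariant. Hence
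\begin{equation}\label{eq-BM}
\E\,\varphi_\lambda(B_s)=\exp\left(\frac s2\big(|\lambda|^2-|\rho|^2\big)\right).
\end{equation}

\subsection{The Gibbs measures}

For $\beta>0$, define
\[
k_\beta(P,Q)=c_\beta\exp\left(-\frac\beta2\tr\big(P^{-1}Q+Q^{-1}P\big)\right),
\]
where $c_\beta$ is chosen so that $\int k_\beta(P,Q)\,dQ=1$. Both $k_\beta$ and $p_{1/\beta}$ are positive, bounded, continuous and symmetric Markov kernels. They are invariant under $G$ and under the simultaneous inversion of $P$ and $Q$.

\begin{definition}
On a finite network with root $o$, the sigma model with weights $(w_e)_{e\in E}$ is the probability measure on $X^{V'}$ proportional to
\begin{equation}\label{eq-gibbs}
\prod_{e=\{i,j\}}w_e(P_i,P_j)\prod_{i\in V'}dP_i,\qquad P_o=I.
\end{equation}
The \emph{standard model} has $w_e=k_{\beta_e}$. The \emph{heat kernel model} has $w_e=p_{1/\beta_e}$.
\end{definition}

The measure \eqref{eq-gibbs} is finite, because the product over the edges of a spanning tree is a probability density and the other factors are bounded. A wired boundary condition is obtained by merging the boundary into the root. An external field $h$ is obtained by joining every vertex to an additional root by an edge of conductance $h$.

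\begin{lemma}\label{lem-sym}
In both models, the law of $(P_i)$ is invariant under $(P_i)\mapsto(kP_ik^*)$, $k\in K$, and under $(P_i)\mapsto(P_i^{-1})$. The expectation of a non-negative $G$-invariant function of $(P_i)_{i\in V}$ does not depend on the choice of the root.
\end{lemma}

\begin{proof}
The two maps fix $I$ and preserve the weights and the volume, which proves the first claim. For the second, write $P_i=g_ig_i^*$ with $g_o=I$ and lift the integrals to $G^{V'}$. Given $j\ne o$, use the new variables $g_i'=g_j^{-1}g_i$, $i\ne j$. This substitution preserves the Haar measure because $G$ is unimodular. It leaves a $G$-invariant integrand unchanged, and it moves the root to $j$.
\end{proof}

\section{Log-concavity of the horospherical marginal}\label{sec-concave}

From now on $t_i=t(P_i)$, so that $t_o=0$. This section is devoted to the following result.

\begin{theorem}\label{thm-concave}
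For the standard model and for the heat kernel model on any finite rooted network, the law of $t=(t_i)_{i\in V'}$ has a density on $\fa^{V'}$ of the form
\begin{equation}\label{eq-concave}
e^{-\mathcal E(t)/2}\,q(t),
\end{equation}
where $q$ is log-concave.
\end{theorem}

On a tree with heat kernel weights, the increments of $t$ are independent Gaussian vectors and $\log q$ is affine. The content of the theorem is that the interaction created by the $N$-components around cycles is convex.

\subsection{An auxiliary lemma}

We use two known results. The first is Pr\'ekopa's theorem \cite{Pre}: marginals of log-concave functions are log-concave. The second is the following special case of \cite[Theorem 1.1]{Ber06}.

\begin{theorem}[Berndtsson]\label{thm-ber}
Let $\Phi(\tau,z)$ be plurisubharmonic on $\C^l\times\C^m$, and let
\[
\mathcal K_\tau(0)=\sup\left\{|F(0)|^2:\ F\text{ entire on }\C^m,\ \int_{\C^m}|F(z)|^2e^{-\Phi(\tau,z)}\,dz\le1\right\}
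\]
be the value at the origin of the weighted Bergman kernel. Then $\tau\mapsto\log\mathcal K_\tau(0)$ is plurisubharmonic or identically $-\infty$.
\end{theorem}

The fact that a circle symmetry turns this statement into a Pr\'ekopa theorem is also due to Berndtsson \cite{Ber98,Ber06}; see \cite[Section 6]{Berm} for a version with compact groups and applications to mean field models. We need a circle acting with unequal weights, and we include the short argument.

\begin{lemma}\label{lem-prekopa}
Let $d_1,\dots,d_m$ be positive integers and put $r_\theta z=(e^{\ii d_1\theta}z_1,\dots,e^{\ii d_m\theta}z_m)$. Let $f_1,\dots,f_M$ be holomorphic polynomials on $\C^m$ such that $|f_\kappa\circ r_\theta|=|f_\kappa|$ for all $\theta$, and let $\ell_1,\dots,\ell_M$ be real linear forms on $\R^l$. If
\[
Z(t)=\int_{\C^m}\exp\Big(-\sum_{\kappa=1}^Me^{\ell_\kappa(t)}|f_\kappa(z)|^2\Big)\,dz
\]
is finite for every $t\in\R^l$, then $Z$ is log-concave.
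\end{lemma}

\begin{proof}
Extend the forms $\ell_\kappa$ to complex linear forms on $\C^l$. The function
\[
\Phi(\tau,z)=\sum_\kappa\big|e^{\ell_\kappa(\tau)/2}f_\kappa(z)\big|^2=\sum_\kappa e^{\ell_\kappa(\operatorname{Re}\tau)}|f_\kappa(z)|^2
\]
is a sum of squared moduli of entire functions, so it is plurisubharmonic.

Fix $\tau$, and let $F$ be entire and square integrable for the finite measure $e^{-\Phi(\tau,z)}dz$. Since every $d_a$ is positive, the mean value property of $\zeta\mapsto F(\zeta^{d_1}z_1,\dots,\zeta^{d_m}z_m)$ shows that the average of $F(r_\theta z)$ over $\theta$ is $F(0)$. The measure is invariant under $r_\theta$, and therefore
\[
\int F(z)e^{-\Phi(\tau,z)}\,dz=F(0)\,Z(\operatorname{Re}\tau).
\]
The Cauchy--Schwarz inequality gives $|F(0)|^2Z(\operatorname{Re}\tau)\le\int|F|^2e^{-\Phi}dz$, with equality when $F$ is constant. Thus $\mathcal K_\tau(0)=1/Z(\operatorname{Re}\tau)$.

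By Theorem \ref{thm-ber}, $\tau\mapsto-\log Z(\operatorname{Re}\tau)$ is plurisubharmonic. A finite plurisubharmonic function which does not depend on $\operatorname{Im}\tau$ is convex.
\end{proof}

\subsection{The standard model}

\begin{proof}[Proof of Theorem \ref{thm-concave} for the standard model]
Write $P_i=g_ig_i^*$ with $g_i=u_ie^{t_i/2}$ as in \eqref{eq-horo}. The matrix $u_i^{-1}u_j$ is lower triangular with unit diagonal, so
\[
\tr(P_i^{-1}P_j)=\|g_i^{-1}g_j\|^2=\tr e^{t_j-t_i}+\sum_{a>b}e^{t_j^b-t_i^a}\big|(u_i^{-1}u_j)_{ab}\big|^2.
\]
The action therefore splits as
\begin{equation}\label{eq-action}
H:=\sum_{e=\{i,j\}}\frac{\beta_e}2\tr\big(P_i^{-1}P_j+P_j^{-1}P_i\big)=\sum_{e=\{i,j\}}\beta_e\tr\cosh(t_i-t_j)+\Phi(t,u),
\end{equation}
where
\[
\Phi(t,u)=\sum_{e=\{i,j\}}\frac{\beta_e}2\sum_{a>b}\Big(e^{t_j^b-t_i^a}\big|(u_i^{-1}u_j)_{ab}\big|^2+e^{t_i^b-t_j^a}\big|(u_j^{-1}u_i)_{ab}\big|^2\Big).
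\]
We check that Lemma \ref{lem-prekopa} applies to
\[
Z(t)=\int_{N^{V'}}e^{-\Phi(t,u)}\prod_{i\in V'}du_i,
\]
in the coordinates $u_i=\exp(\sum_{\alpha>0}z_{i,\alpha}E_{-\alpha})$. The entries $(u_i^{-1}u_j)_{ab}$ are holomorphic polynomials in $z$, so $\Phi$ has the required form.

Next, choose $\xi\in\fa$ such that $\langle\alpha,\xi\rangle=1$ for every simple root. Then $\langle\alpha,\xi\rangle$ is a positive integer for every $\alpha>0$. The simultaneous conjugation
\[
u_i\longmapsto e^{-\ii\theta\xi}u_ie^{\ii\theta\xi},\qquad i\in V,
\]
fixes $u_o=I$ and multiplies $z_{i,\alpha}$ by $e^{\ii\theta\langle\alpha,\xi\rangle}$. It multiplies $(u_i^{-1}u_j)_{ab}$ by $e^{\ii\theta(\xi^b-\xi^a)}$, which has modulus one. This is the required circle symmetry.

Finally, let $\mathcal T$ be a spanning tree, oriented away from $o$. For fixed $t$ there is $c>0$ such that
\[
\Phi(t,u)\ge c\sum_{(i,j)\in\mathcal T}\|u_i^{-1}u_j-I\|^2.
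\]
The passage to the variables $u_i^{-1}u_j$, $(i,j)\in\mathcal T$, preserves the Haar measure. Moreover $\int_Ne^{-c\|u-I\|^2}du<\infty$, because $\log u$ is a polynomial in $u-I$. Hence $Z(t)<\infty$.

It follows that $Z$ is log-concave. By \eqref{eq-vol} and \eqref{eq-action}, the density of $t$ is \eqref{eq-concave} with
\[
q(t)=C\,Z(t)\exp\bigg(2\sum_{i\in V'}\langle\rho,t_i\rangle-\sum_{e=\{i,j\}}\beta_e\sum_{a=1}^n\psi(t_i^a-t_j^a)\bigg),
\]
where $\psi(x)=\cosh x-x^2/2$. The function $\psi$ is convex, so $q$ is log-concave.
\end{proof}

\subsection{The heat kernel model}

We approximate each edge by a long path carrying standard weights. For $s,b>0$ and $m\ge1$, let $\kappa_{s,b,m}$ be the composition of the $m+2$ Markov kernels
\[
k_b,\ \underbrace{k_{m/s},\ \dots,\ k_{m/s}}_{m},\ k_b,
\]
and let $\kappa_{s,b}$ be the composition of $k_b$, $p_s$ and $k_b$. The following form of the central limit theorem is proved in the appendix.

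\begin{lemma}\label{lem-clt}
As $m\to\infty$, the kernels $\kappa_{s,b,m}$ remain uniformly bounded and converge pointwise to $\kappa_{s,b}$. As $b\to\infty$, the kernels $\kappa_{s,b}$ remain uniformly bounded and converge pointwise to $p_s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-concave} for the heat kernel model]
Replace each edge $e$ by a path with conductances $b,m\beta_e,\dots,m\beta_e,b$, the middle value being repeated $m$ times. Consider the standard model on this subdivided network. Its marginal on $V'$ is the sigma model with weights $\kappa_{1/\beta_e,b,m}$.

Let $y$ denote the $\fa$-components of the spins at the new vertices. By the series law, the Dirichlet form of the subdivided network is
\[
\mathcal E_b(t)+\mathcal Q(y-At).
\]
Here $\mathcal E_b$ is the Dirichlet form on $(V,E)$ with conductances $(1/\beta_e+2/b)^{-1}$, the linear map $A$ is the harmonic interpolation along the paths, and $\mathcal Q$ is a positive definite quadratic form. By the case already proved, the density of $(t,y)$ is $e^{-\mathcal E_b(t)/2}$ times a log-concave function of $(t,y)$. Pr\'ekopa's theorem then shows that the density of $t$ is $e^{-\mathcal E_b(t)/2}q_{b,m}(t)$ with $q_{b,m}$ log-concave.

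We now let $m\to\infty$, and afterwards $b\to\infty$. In each of these limits, the product of the weights over a spanning tree is a probability density converging pointwise to a probability density. It converges in $L^1(X^{V'})$ by Scheff\'e's lemma. The other factors converge pointwise and boundedly by Lemma \ref{lem-clt}. Thus the sigma models converge in total variation, and along a subsequence the densities of $t$ converge almost everywhere.

The form $\mathcal E_b$ does not depend on $m$ and tends to $\mathcal E$ as $b\to\infty$. So the log-concave factors also converge almost everywhere along the subsequence. Their lower limit is log-concave, which gives \eqref{eq-concave}.
\end{proof}

\subsection{Gaussian domination}

\begin{corollary}\label{cor-GD}
In both models, the function
\[
f\longmapsto\frac12\Gamma(f)-\log\E\exp\Big(\sum_{i\in V'}\langle f_i,t_i\rangle\Big)
\]
is finite and convex on $\fa^{V'}$.
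\end{corollary}

\begin{proof}
Put $\widehat f_i=\sum_j\Gamma_{ij}f_j$. Completing the square in \eqref{eq-concave} gives
\[
\E\exp\Big(\sum_i\langle f_i,t_i\rangle\Big)=e^{\Gamma(f)/2}\int e^{-\mathcal E(t-\widehat f\,)/2}\,q(t)\,dt.
\]
The integral is finite, since $\log q$ is bounded above by an affine function. The integrand is log-concave in $(t,f)$, so the integral is log-concave in $f$ by Pr\'ekopa's theorem.
\end{proof}

\section{Comparison with Brownian motion}\label{sec-compare}

\subsection{Spherical functions of the relative position}

Corollary \ref{cor-GD} controls the fluctuations of $t$ around its mean. It says nothing directly about this mean, nor about the $N$-components. Both are handled by the $K$-invariance of the model. For $\lambda\in\fa$, let $\mathcal C(\lambda)$ be the convex hull of the points $\pm w\lambda$, $w\in W$.

\begin{theorem}\label{thm-compare}
Consider the standard model or the heat kernel model on a finite network. Let $i,j\in V$ and $R=R(i,j)$. Then
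\begin{align}
\E\,\varphi_\lambda(P_i,P_j)&\le\E\,\varphi_\lambda(B_R)=e^{R(|\lambda|^2-|\rho|^2)/2}&&\text{if }\rho\in\mathcal C(\lambda),\label{eq-upper}\\
\E\,\varphi_\lambda(P_i,P_j)&\ge\E\,\varphi_\lambda(B_R)=e^{R(|\lambda|^2-|\rho|^2)/2}&&\text{if }\lambda\in\mathcal C(\rho).\label{eq-lower}
\end{align}
In particular, for every highest weight $\mu$,
\begin{equation}\label{eq-charbound}
\E\,\chi_\mu(P_i^{-1}P_j)\le\chi_\mu(I)\,e^{R\langle\mu,\mu+2\rho\rangle/2}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $i\ne j$ and, by Lemma \ref{lem-sym}, that $i$ is the root. Then $\Gamma_{jj}=R$. The law of $P_j$ is $K$-invariant, so \eqref{eq-sph} gives
\[
\E\,\varphi_\lambda(P_j)=\E\,e^{\langle\lambda-\rho,t_j\rangle}.
\]
Define
\[
\Psi(\lambda)=\frac R2\big(|\lambda|^2-|\rho|^2\big)-\log\E\,\varphi_\lambda(P_j).
\]
Up to an affine function of $\lambda$, this is the function of Corollary \ref{cor-GD} evaluated at $f=(\lambda-\rho)\mathbf 1_{\{j\}}$. Hence $\Psi$ is finite and convex.

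By \eqref{eq-weyl}, $\Psi(\rho)=0$ and $\Psi$ is $W$-invariant. It is also even, because $P_j$ and $P_j^{-1}$ have the same law. Consequently $\Psi(\lambda')\le\Psi(\lambda)$ whenever $\lambda'\in\mathcal C(\lambda)$. Together with \eqref{eq-BM}, this proves \eqref{eq-upper} and \eqref{eq-lower}.

In view of \eqref{eq-char}, it remains to check that $\rho\in\mathcal C(\rho+\mu)$. Let $w_0$ be the longest element of $W$. Since $-w_0\rho=\rho$, the point
\[
\nu=\rho+\tfrac12(\mu-w_0\mu)
\]
belongs to $\mathcal C(\rho+\mu)$. As $\mu$ is dominant, $\mu-w_0\mu$ is a non-negative combination of positive roots. Let $\eta\in\fa$, and let $\eta^+$ be its dominant $W$-conjugate. Then
\[
\langle\rho,\eta\rangle\le\langle\rho,\eta^+\rangle\le\langle\nu,\eta^+\rangle\le\max_{x\in\mathcal C(\rho+\mu)}\langle x,\eta\rangle.
\]
So no linear form separates $\rho$ from $\mathcal C(\rho+\mu)$.
\end{proof}

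\begin{remark}
For the heat kernel model on a tree rooted at $i$, the spin $P_j$ has the law of $B_R$, so all the inequalities of Theorem \ref{thm-compare} are equalities. The upper bounds cannot be improved for the standard model either. Indeed, by Lemma \ref{lem-clt} and Fatou's lemma, they are approached on long paths whose total resistance tends to $R$.
\end{remark}

\subsection{Moments}

\begin{corollary}\label{cor-moments}
In both models, for all $i,j\in V$ and all integers $k\ge1$,
\begin{equation}\label{eq-moments}
\E\big[(\tr P_i^{-1}P_j)^k\big]\le n^k\exp\left(\frac{k(k+2|\rho|)}2R(i,j)\right).
\end{equation}
The exponential moment $\E\exp\big(k\dist(P_i,P_j)/\sqrt n\big)$ is at most twice the right-hand side. If $G=\mathbf{GL}(n,\C)$, then $2|\rho|$ may be replaced by $n-1$.
\end{corollary}

\begin{proof}
The function $(\tr g)^k$ is the character of $(\C^n)^{\otimes k}$. It is a sum of irreducible characters $\chi_\mu$ whose degrees add up to $n^k$. The weights of $\C^n$ are the forms $t\mapsto t^a$ on $\fa$, and they have norm at most one. Each $\mu$ that occurs is a sum of $k$ of them. Thus $\langle\mu,\mu+2\rho\rangle\le k^2+2k|\rho|$, and \eqref{eq-moments} follows from \eqref{eq-charbound}.

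For $G=\mathbf{GL}(n,\C)$ we have $2\rho=\operatorname{diag}(n-1,n-3,\dots,1-n)$, so that $\langle\mu,2\rho\rangle\le k(n-1)$.

If $e^{x_1},\dots,e^{x_n}$ are the eigenvalues of $P^{-1}Q$, then $\dist(P,Q)^2=\sum_ax_a^2$. Therefore
\[
e^{k\dist(P,Q)/\sqrt n}\le\max_ae^{k|x_a|}\le(\tr P^{-1}Q)^k+(\tr Q^{-1}P)^k,
\]
which gives the bound on the exponential moment.
\end{proof}

This proves Theorem \ref{thm-intro}. Its last assertion follows from $R(i,j)\le R(o,i)+R(o,j)$, because in a wired box each term is at most the resistance from a vertex of $\Z^d$ to infinity.

\section{Symmetry breaking, Goldstone modes and planar correlations}\label{sec-appl}

\subsection{Order at every temperature}

We first treat the setting of \cite{SZ}. Let $\Lambda=(\Z/L\Z)^d$ with $L\ge3$, and consider the probability measure on $X^\Lambda$ proportional to
\begin{equation}\label{eq-torus}
\exp\bigg(-\frac\beta2\sum_{i\sim j}\tr\big(P_i^{-1}P_j+P_j^{-1}P_i\big)-\frac h2\sum_i\tr\big(P_i+P_i^{-1}\big)\bigg)\prod_{i\in\Lambda}dP_i,
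\end{equation}
where the first sum runs over the edges of $\Lambda$.

\begin{theorem}\label{thm-torus}
Let $d\ge3$. There is a constant $C_d$, depending only on $d$, such that for all $\beta,h>0$, all $L\ge 3$ and all integers $k\ge1$,
\[
\E\big[(\tr P_0)^k\big]\le n^k\exp\left(\frac{k(k+2|\rho|)}2\Big(\frac{C_d}\beta+\frac1{h|\Lambda|}\Big)\right).
\]
In particular, for every $\beta>0$, all moments are bounded uniformly in the range $h|\Lambda|\ge1$.
\end{theorem}

\begin{proof}
The measure \eqref{eq-torus} is the standard model on $\Lambda\cup\{o\}$, where every site is joined to $o$ with conductance $h$. Let $\varepsilon(p)=2\sum_{a=1}^d(1-\cos p_a)$, where $p$ ranges over $(2\pi\Z/L)^d\cap(-\pi,\pi]^d$. Fourier inversion gives
\[
R(o,0)=\frac1{|\Lambda|}\sum_p\frac1{\beta\varepsilon(p)+h}\le\frac1{h|\Lambda|}+\frac1{\beta|\Lambda|}\sum_{p\ne0}\frac1{\varepsilon(p)}.
\]
Since $\varepsilon(p)\ge4|p|^2/\pi^2$ and $d\ge3$, the last term is at most $C_d/\beta$. Now apply \eqref{eq-moments}.
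\end{proof}

\begin{remark}
For $d=2$ and $d=1$, the same proof applies with $C_d$ replaced by $C\log L$ and $CL$ respectively. For $h|\Lambda|\ge1$, the moments thus remain bounded as long as $|\Lambda|\le e^{C'\beta}$, respectively $|\Lambda|\le C'\beta$. These are the ranges anticipated in \cite{SZ} for the hyperbolic plane.
\end{remark}

We turn to infinite networks. A Gibbs measure is a probability measure on $X^V$ whose conditional law on any finite set of vertices, given the other spins, has a density proportional to the product of the weights of the edges meeting this set. The group $G$ acts on the set of Gibbs measures. Since $X$ is not compact, it is not clear a priori that this set is non-empty. Recall that a network is transient when the resistances to infinity $R_j=R(j,\infty)$ are finite.

\begin{theorem}\label{thm-transient}
On every transient network, each of the two models has a Gibbs measure whose stabilizer in $G$ is exactly $K$, and which satisfies
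\[
\E\big[(\tr P_j)^k\big]\le n^ke^{k(k+2|\rho|)R_j/2},\qquad
\E\big[(\tr P_i^{-1}P_j)^k\big]\le n^ke^{k(k+2|\rho|)(R_i+R_j)/2}
\]
for all $i,j\in V$ and all integers $k\ge1$. In particular, on $\Z^d$ with $d\ge3$ and any constant coupling $\beta>0$, every exponential moment of $\dist(P_i,P_j)$ is bounded uniformly in $i$ and $j$.
\end{theorem}

\begin{proof}
Exhaust $V$ by finite sets, and set all the spins outside such a set equal to $I$. This is the model on the finite network in which the complement is merged into the root. By Rayleigh's monotonicity principle, $R(o,j)\le R_j$ in this network. By the triangle inequality, $R(i,j)\le R_i+R_j$.

Corollary \ref{cor-moments} shows that the laws of each $P_j$ are tight. A subsequence of the finite volume measures therefore converges weakly on $X^V$. The moment bounds pass to the limit by lower semicontinuity, and the limit is $K$-invariant.

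The conditional law on a finite set depends on finitely many boundary spins. It is continuous in these spins for the total variation distance: apply Scheff\'e's lemma to a spanning forest rooted at the boundary, the other factors being bounded and continuous. Hence the conditional laws pass to the weak limit, which is a Gibbs measure.

The action of $G$ on $X$ is proper, so the stabilizer of a probability measure on $X$ is compact. The stabilizer of our Gibbs measure is thus a compact subgroup containing $K$. It equals $K$ because $K$ is a maximal compact subgroup.

On $\Z^d$, $d\ge3$, the resistance $R_j$ is finite and independent of $j$, which gives the last assertion.
\end{proof}

\subsection{Goldstone modes}

The upper bound on the covariance given by Corollary \ref{cor-GD} has the right order. The matching lower bound uses the classical Mermin--Wagner argument, whose input is supplied by our moment estimates.

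\begin{proposition}\label{prop-goldstone}
Consider the standard model on a finite rooted network. Put $R_*=\max_jR(o,j)$ and $M=n^2e^{2(1+|\rho|)R_*}$. For every $f\in\R^{V'}$ and every unit vector $Y\in\fa$,
\[
\frac{\Gamma(f)}M\le\Var\Big(\sum_{i\in V'}f_i\langle Y,t_i\rangle\Big)\le\Gamma(f).
\]
\end{proposition}

\begin{proof}
The upper bound says that the convex function of Corollary \ref{cor-GD} has a non-negative Hessian at the origin.

For the lower bound, let $F=\sum_if_i\langle Y,t_i\rangle$ and $v_i=\sum_j\Gamma_{ij}f_j$. Then $\mathcal E(v)=\sum_if_iv_i=\Gamma(f)$. The maps
\[
S_r:(P_i)\longmapsto\big(e^{rv_iY/2}P_ie^{rv_iY/2}\big),\qquad r\in\R,
\]
preserve $\prod_i dP_i$ and translate $t_i$ by $rv_iY$. Thus $F\circ S_r=F+r\Gamma(f)$. With $H$ as in \eqref{eq-action} and $H_r=H\circ S_r$, the integrals
\[
\int e^{-H_r}\prod_idP_i\qquad\text{and}\qquad\int\big(F+r\Gamma(f)\big)e^{-H_r}\prod_idP_i
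\]
do not depend on $r$.

We may differentiate under the integral sign. Indeed, let $\sigma=\sum_i\tr(P_i+P_i^{-1})$. Submultiplicativity of $\|\cdot\|$ along paths from the root gives $\sigma\le C(1+H)^{|V|}$. For $|r|\le1$, the functions $\sigma\circ S_r$ and $\sigma$ are comparable, so $H_r\ge c\,\sigma^{1/|V|}-1$. The first two derivatives of $H_r$ are $O(\sigma^2)$, we have $F=O(\sigma)$, and the volume of $\{\sigma\le x\}$ grows at most polynomially in $x$.

Differentiating at $r=0$, with dots denoting derivatives in $r$, we obtain
\[
\E\dot H=0,\qquad\E\dot H^2=\E\ddot H,\qquad\Cov(F,\dot H)=\Gamma(f).
\]
Under $S_r$, the term $\tr(P_i^{-1}P_j)$ becomes $\|g_i^{-1}e^{r(v_j-v_i)Y/2}g_j\|^2$. The operator norm of $Y$ is at most one, so the second derivative of this term at $r=0$ is at most
\[
(v_i-v_j)^2\|g_i^{-1}\|^2\|g_j\|^2=(v_i-v_j)^2\tr(P_i^{-1})\tr(P_j).
\]
By the Cauchy--Schwarz inequality and \eqref{eq-moments} with $k=2$, we have $\E[\tr(P_i^{-1})\tr(P_j)]\le M$. Hence $\E\ddot H\le M\mathcal E(v)=M\Gamma(f)$, and
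\[
\Gamma(f)^2\le\Var(F)\,\E\dot H^2\le M\,\Gamma(f)\Var(F).\qedhere
\]
\end{proof}

For the measure \eqref{eq-torus} with $d\ge3$ and $h|\Lambda|\ge1$, the Fourier transform of $x\mapsto\Cov(\langle Y,t_0\rangle,\langle Y,t_x\rangle)$ therefore lies between
\[
\frac c{\beta\varepsilon(p)+h}\qquad\text{and}\qquad\frac1{\beta\varepsilon(p)+h},
\]
where $c>0$ does not depend on $h$ or $L$. The field $t$ is thus massless as $h\to0$, at every temperature.

\subsection{Power-law bounds in dimension two}

Assume that $G$ is not abelian, so that $\rho\ne0$. The bounded invariant observable which plays the role of the spin-spin correlation is the zonal spherical function
\[
\varphi_0(e^x)=\prod_{\alpha>0}\frac{\langle\alpha,x\rangle/2}{\sinh(\langle\alpha,x\rangle/2)}\in(0,1],\qquad x\in\fa.
\]
For the heat kernel model on $\Z$, its expectation decays exponentially in the distance between the two sites, by \eqref{eq-BM}. In dimension two, exponential decay does not occur at any coupling.

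\begin{theorem}\label{thm-2d}
Consider either model on the box $[-L,L]^2\cap\Z^2$, with constant coupling $\beta>0$ and free or wired boundary condition. There is a universal constant $C$ such that, for every $x\in\Z^2\setminus\{0\}$ and every highest weight $\mu$,
\begin{align*}
\liminf_{L\to\infty}\E\,\varphi_0(P_0,P_x)&\ge(C|x|)^{-|\rho|^2/(2\pi\beta)},\\
\limsup_{L\to\infty}\E\,\chi_\mu(P_0^{-1}P_x)&\le\chi_\mu(I)\,(C|x|)^{\langle\mu,\mu+2\rho\rangle/(2\pi\beta)}.
\end{align*}
\end{theorem}

\begin{proof}
Since $\Z^2$ is recurrent, the free and wired resistances between $0$ and $x$ have the same limit. This limit is $a(x)/(2\beta)$, where $a(x)=\frac2\pi\log|x|+O(1)$ is the potential kernel of the simple random walk (see \cite{LP,Spi}). It is at most $\log(C|x|)/(\pi\beta)$. Apply \eqref{eq-lower} with $\lambda=0$, and \eqref{eq-charbound}.
\end{proof}

\section{Appendix: approximation of the heat kernel}

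Here we prove Lemma \ref{lem-clt}. Let $T_\beta$ be the operator with kernel $k_\beta$. It is a self-adjoint contraction of $L^2(X)$. In normal coordinates,
\[
T_\beta f(gg^*)=\E f\big(ge^{Y_\beta}g^*\big),
\]
where the random vector $Y_\beta\in\mathfrak p$ has a density proportional to
\[
e^{-\beta(\tr\cosh Y-n)}J(Y).
\]
The Jacobian $J$ of the exponential map is continuous and even, with $J(0)=1$ and $J(Y)\le e^{C|Y|}$. Moreover $\tr\cosh Y-n$ is at least $|Y|^2/2$, and equals $|Y|^2/2+O(|Y|^4)$ near the origin. By dominated convergence, as $\beta\to\infty$, the symmetric vector $\sqrt\beta\,Y_\beta$ converges with all its moments to a standard Gaussian vector of $\mathfrak p$.

Let $f\in C_c^\infty(X)$, viewed as a right $K$-invariant function on $G$, and put
\[
D_Yf(g)=\frac d{dr}\Big|_{r=0}f(ge^{rY/2}).
\]
Right translations are isometries of $L^2(G)$. Taylor's formula therefore gives, for all $Y\in\mathfrak p$,
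\[
\Big\|f(\cdot\,e^{Y/2})-f-D_Yf-\tfrac12D_Y^2f\Big\|_{L^2}\le\tfrac16\|D_Y^3f\|_{L^2}\le C_f|Y|^3.
\]
For an orthonormal basis $(Y_a)$ of $\mathfrak p$ we have $\sum_aD_{Y_a}^2f=\Delta f$. Taking $Y=Y_\beta$ and averaging, we find
\[
\beta(T_\beta f-f)\longrightarrow\tfrac12\Delta f\qquad\text{in }L^2(X).
\]
As $X$ is complete, $C_c^\infty(X)$ is a core for $\Delta$ \cite{Str}. The Trotter--Chernoff theorem \cite[Chapter 1, Theorem 6.5]{EK} states that, for contractions, this convergence on a core implies
\[
(T_{m/s})^m\longrightarrow e^{s\Delta/2}\qquad\text{strongly in }L^2(X).
\]

Consequently,
\[
\kappa_{s,b,m}(P,Q)=\big(k_b(P,\cdot),(T_{m/s})^mk_b(Q,\cdot)\big)_{L^2}\longrightarrow\kappa_{s,b}(P,Q),
\]
and $\kappa_{s,b,m}\le\|k_b(I,\cdot)\|_{L^2}^2$ for every $m$. This is the first assertion of the lemma. For the second, write
\[
\kappa_{s,b}(P,Q)=\iint k_b(P,P')\,p_s(P',Q')\,k_b(Q',Q)\,dP'\,dQ'.
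\]
The kernel $p_s$ is bounded and continuous, and $k_b(P,P')\,dP'$ converges weakly to the Dirac mass at $P$ as $b\to\infty$. Hence $\kappa_{s,b}\le\sup p_s$ and $\kappa_{s,b}\to p_s$ pointwise. \qed

\begin{thebibliography}{99}

\bibitem{BH} R. Bauerschmidt and T. Helmuth, \emph{Spin systems with hyperbolic symmetry: a survey}, Proc. Int. Cong. Math. 2022, Vol. 5, EMS Press, 3986--4008.

\bibitem{BHS} R. Bauerschmidt, T. Helmuth, and A. Swan, \emph{Dynkin isomorphism and Mermin--Wagner theorems for hyperbolic sigma models and recurrence of the two-dimensional vertex-reinforced jump process}, Ann. Probab. \textbf{47} (2019), 3375--3396.

\bibitem{Berm} R. J. Berman, \emph{Ensemble equivalence for mean field models and plurisubharmonicity}, arXiv:2104.09149.

\bibitem{Ber98} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. \textbf{312} (1998), 785--792.

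\bibitem{Ber06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier \textbf{56} (2006), 1633--1662.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{DSZ} M. Disertori, T. Spencer, and M. R. Zirnbauer, \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math. Phys. \textbf{300} (2010), 435--486.

\bibitem{DNS} A. Duncan, M. Niedermaier, and E. Seiler, \emph{Vacuum orbit and spontaneous symmetry breaking in hyperbolic sigma-models}, Nuclear Phys. B \textbf{720} (2005), 235--288.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov processes: characterization and convergence}, Wiley, 1986.

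\bibitem{GW} R. Gade and F. Wegner, \emph{The $n=0$ replica limit of $U(n)$ and $U(n)/SO(n)$ models}, Nuclear Phys. B \textbf{360} (1991), 213--218.

\bibitem{Hel} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem{NS} M. Niedermaier and E. Seiler, \emph{Structure of the space of ground states in systems with non-amenable symmetries}, Comm. Math. Phys. \textbf{270} (2007), 373--443.

\bibitem{Pre} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{SZ} T. Spencer and M. R. Zirnbauer, \emph{Spontaneous symmetry breaking of a hyperbolic sigma model in three dimensions}, Comm. Math. Phys. \textbf{252} (2004), 167--187.

\bibitem{Spi} F. Spitzer, \emph{Principles of random walk}, second ed., Springer, 1976.

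\bibitem{Str} R. S. Strichartz, \emph{Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. \textbf{52} (1983), 48--79.

\bibitem{Weg} F. Wegner, \emph{The mobility edge problem: continuous symmetry and a conjecture}, Z. Phys. B \textbf{35} (1979), 207--210.

\end{thebibliography}

\end{document}
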